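\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\K}{\mathrm{K}}
\newcommand{\KM}{\mathrm{K}^{\mathrm{M}}}
\newcommand{\KMhat}{\widehat{\mathrm{K}}^{\mathrm{M}}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\lod}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
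\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}

\title{The Nesterenko--Suslin bound for local rings is optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that the factor $(n-1)!$ in the comparison of Milnor and Quillen $\K$-theory of local rings cannot be improved. Every prime power dividing $(n-1)!$ is the order of an element in the kernel of $\KM_n(A)\to\K_n(A)$ for some Artinian local ring $A$. In particular, $\KM_3$ of a local ring need not inject into $\K_3$, and $p$-torsion occurs in the kernel for some local $\bF_p$-algebra exactly when $n>p$. After raising the degree by two, we obtain examples which are integral domains. As applications, we determine the exponent of the kernel of the map from differential forms to Hochschild homology, and we find finite rings whose motivic spectral sequence does not degenerate.
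\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The Milnor $\K$-groups $\KM_n(A)$ of a commutative local ring $A$ are the graded pieces of the tensor algebra on $A^\times$ modulo the Steinberg relations $u\otimes(1-u)=0$. Multiplication of classes in $\K_1(A)$ defines a comparison map
\[
\iota\colon\KM_n(A)\longrightarrow\K_n(A)
\]
to Quillen's $\K$-groups. A map in the other direction, whose composition with $\iota$ is multiplication by $(-1)^{n-1}(n-1)!$ on $\KM_n(A)$, was constructed by Suslin~\cite{suslin} for infinite fields and by Nesterenko and Suslin~\cite{ns} for local rings with infinite residue field; see also Guin~\cite{guin}. Kerz~\cite[Prop.~10]{kerz-finite} extended this to all local rings, with $\KM_n$ replaced by his improved Milnor $\K$-groups $\KMhat_n$. Thus, the kernel of the comparison map is killed by $(n-1)!$. The purpose of this paper is to prove that no smaller positive integer has this property.

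The known cases might lead one to expect a much smaller kernel. Suppose that the residue field of $A$ is infinite.
\begin{enumerate}
\item[(a)] The map $\iota$ is an isomorphism for $n\leq 2$; see van der Kallen~\cite{vdk}.
\item[(b)] If $A$ is a field, then $\iota$ is injective for $n=3$; see~\cite[Sec.~VI.4]{kbook}.
\item[(c)] If $A$ is a field of characteristic $p$, then the kernel has no $p$-torsion in any degree, since $\KM_n(A)$ has none by Izhboldin~\cite{izhboldin}.
\item[(d)] Statements (b) and (c) extend to regular local rings containing a field, by Kerz's proof of the Gersten conjecture~\cite{kerz-gersten}.
\item[(e)] If $A$ is a formally real field, then $\{-1,-1,-1,-1\}$ is an element of order $2$ in the kernel.
\end{enumerate}
For singular rings, the general bound is what one uses in practice, as in Morrow's comparison of the two theories on infinitesimal thickenings~\cite[Sec.~6.1]{morrow}. To our knowledge, it has been open whether (b) holds for all local rings, and whether the kernel can contain an element of order greater than $2$.

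\subsection{Results}

Our main theorem answers both questions.

\begin{theorem}\label{thm:main}
Let $p^s>1$ be a prime power dividing $(n-1)!$ and let $k$ be any field of characteristic $p$. There exist an Artinian local ring $A$ of characteristic $p^s$ with residue field $k$ and a class $\xi\in\KM_n(A)$ with the following properties.
\begin{enumerate}
\item[{\em (1)}] {\em Vanishing:} the image of $\xi$ in $\K_n(A)$ is zero.
\item[{\em (2)}] {\em Order:} the class $\xi$ has order $p^s$, as do its images in $\KM_n(A)/p^s$ and in $\KMhat_n(A)$.
\item[{\em (3)}] {\em Finiteness:} if $s=1$, then $A$ is a finite-dimensional $k$-algebra. If $k$ is finite, then so is $A$.
\end{enumerate}
\end{theorem}

Combining the theorem with the Nesterenko--Suslin bound gives the following.

\begin{corollary}[The exponent of the kernel]\label{cor:exponent}
Let $A$ range over the local rings with infinite residue field.
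\begin{enumerate}
\item[{\em (i)}] The least positive integer which kills the kernel of $\KM_n(A)\to\K_n(A)$ for all $A$ is $(n-1)!$.
\item[{\em (ii)}] The map is injective for all $A$ if and only if $n\leq 2$.
\item[{\em (iii)}] The kernel has no $p$-torsion for all $A$ of characteristic $p$ if and only if $n\leq p$.
\end{enumerate}
\end{corollary}

\begin{example}[Degree three]\label{ex:three}
Let $k$ be a field of characteristic $2$ and let
\[
A=k[y_0,y_1,y_2,e_0,e_1,e_2,m]\big/\bigl((y_0^2,\,y_1^2,\,y_2^2,\ y_0e_0+y_1e_1+y_2e_2)+(e_0,e_1,e_2,m)^2\bigr).
\]
Then $\sum_{i<j}\{1+y_iy_jm,\,1+e_i,\,1+e_j\}$ is nonzero in $\KM_3(A)$ and zero in $\K_3(A)$. This is checked in Example~\ref{ex:check}.
\end{example}

The phenomenon does not depend on the presence of nilpotent elements.

\begin{theorem}[Integral domains]\label{thm:domain}
Let $p^s>1$ be a prime power dividing $(n-3)!$. There is a local domain $R_0$, essentially of finite type over $\bZ$ and with infinite residue field, such that the kernel of $\KM_n(R_0)\to\K_n(R_0)$ contains an element of order $p^s$. If $s=1$, then $R_0$ can be chosen to have characteristic $p$.
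\end{theorem}

\begin{warning}
We do not determine the exact exponent within the class of domains, where we have only placed it between $(n-3)!$ and $(n-1)!$. Nor do we determine it within the class of $\bF_p$-algebras, where we produce only elements of order $p$. None of our rings is normal.
\end{warning}

\subsection{Construction}

Let $I$ be an ideal of square zero in a local ring $A$. Matrices with entries in $I$ commute with one another, and commuting automorphisms have a symbol in Quillen $\K$-theory. Applying this to elementary matrices arranged in a cycle gives classes $\lod{x_1,\ldots,x_n}\in\K_n(A)$ for $x_i\in I$. The idea of forming these classes is due to Loday~\cite{loday-symbols}. In characteristic zero, they were studied by Geller and Weibel~\cite{geller-weibel} by means of cyclic homology. We need two integral statements, which we prove directly. The class $\lod{x_1,\ldots,x_n}$ depends only on the tensor $x_1\otimes\cdots\otimes x_n\in I^{\otimes_An}$, and
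\[
\iota\{1+x_1,\ldots,1+x_n\}=\sum_{\pi\in\Sigma_n,\ \pi(1)=1}\sgn(\pi)\,\lod{x_1,x_{\pi(2)},\ldots,x_{\pi(n)}}.
\]

Now take $A=S\oplus M\oplus N$, where $M$ and $N$ are modules over a local ring $S$, and set $r=n-1$. A sum of symbols $\{1+m,1+x_1,\ldots,1+x_r\}$ with $m\in M$ and $x_i\in N$ has a leading term in $M\otimes_S\Lambda^r_SN$, which is an invariant of its class in Milnor $\K$-theory. By the formula above, its class in Quillen $\K$-theory depends only on the image of the leading term under the antisymmetrization map
\[
M\otimes_S\Lambda^r_SN\longrightarrow M\otimes_SN^{\otimes_Sr}.
\]
It is classical that antisymmetrization need not be injective for nonflat modules. We use a module with one generic linear relation, of the kind appearing in the counterexamples of Cartier~\cite{cartier} and Cohn~\cite{cohn} to the Poincar\'e--Birkhoff--Witt theorem. A duality argument then produces elements of every prime power order dividing $r!$ in the kernel.

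\subsection{Applications}

For a commutative algebra $A$ over a ring $C$, the antisymmetrization map $\Omega^n_{A/C}\to\HH_n(A/C)$ has kernel killed by $n!$; see~\cite[Sec.~1.3]{loday-book}. Antieau, Bhatt, and Mathew~\cite{abm} showed that the Hochschild--Kostant--Rosenberg spectral sequence of a smooth projective variety in characteristic $p$ need not degenerate. Our rings exhibit a local failure of the same kind.

\begin{corollary}[Hochschild homology (Proposition~\ref{prop:hh})]
The least positive integer which kills the kernel of $\Omega^n_{A/\bZ}\to\HH_n(A/\bZ)$ for all commutative rings $A$ is $n!$. If $k$ is a field of characteristic $p$, then $\Omega^n_{A/k}\to\HH_n(A/k)$ is injective for all commutative $k$-algebras $A$ if and only if $n<p$.
\end{corollary}

Elmanto and Morrow~\cite{em} have extended motivic cohomology and the motivic spectral sequence to singular schemes over a field. Theorem~\ref{thm:main} gives nonzero differentials in dimension zero.

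\begin{corollary}[Motivic differentials (Proposition~\ref{prop:motivic})]
For every prime $p$ and every $n>p$, there is a finite local $\bF_p$-algebra $A$ whose motivic spectral sequence has a nonzero differential with target a subquotient of $\mathrm{H}^n_{\mathrm{mot}}(A,\bZ(n))$.
\end{corollary}

\paragraph{Outline.}
Section~\ref{sec:symbols} recalls the symbols of commuting automorphisms, and Section~\ref{sec:loday} establishes the formula above. Section~\ref{sec:alt} contains the multilinear algebra. We prove Theorem~\ref{thm:main} in Section~\ref{sec:artin} and Theorem~\ref{thm:domain} in Section~\ref{sec:domains}. The applications are in Section~\ref{sec:applications}.

\paragraph{Background.}
The proof of Theorem~\ref{thm:main} uses two facts about Quillen $\K$-theory: the additivity theorem for exact sequences of exact functors~\cite{quillen}, and the natural graded-commutative ring structure on $\K_*$ of a commutative ring. In Section~\ref{sec:domains} we also use the $\K$-theory of perfect complexes over a derived quotient and the projection formula for transfers.

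\paragraph{Notation.}
Rings are commutative. For a module $T$ over a ring $S$, we write $S\oplus T$ for the trivial square-zero extension. The symbol $\Lambda^r$ denotes the exterior power, $\Sigma_n$ the symmetric group, and $E_{i,j}$ the matrix sending the $j$th basis vector to the $i$th and the others to zero. Tensor products and Hochschild homology are underived unless stated otherwise.

\section{Commuting automorphisms}\label{sec:symbols}

The following construction is standard. It goes back to Milnor~\cite[Sec.~8]{milnor} in degree $2$, and it underlies Grayson's weight filtration~\cite{grayson}.

\begin{definition}[Symbols]\label{def:symbol}
Let $V$ be a finitely generated projective module over a ring $A$, and let $g_1,\ldots,g_n$ be commuting automorphisms of $V$, where $n\geq 1$. Put $L=\bZ[t_1^{\pm1},\ldots,t_n^{\pm1}]$ and let $t_i$ act on $V$ by $g_i$. Then $-\otimes_LV$ is an exact functor from finitely generated projective $L$-modules to finitely generated projective $A$-modules. We define
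\[
[V;g_1,\ldots,g_n]\in\K_n(A)
\]
to be the image under this functor of the product of the classes $[t_1],\ldots,[t_n]\in\K_1(L)$.
\end{definition}

\begin{lemma}\label{lem:symbol}\leavevmode
\begin{enumerate}
\item[{\em (a)}] If $A$ is local and $u_1,\ldots,u_n\in A^\times$, then $[A;u_1,\ldots,u_n]=\iota\{u_1,\ldots,u_n\}$.
\item[{\em (b)}] The symbol depends only on the isomorphism class of $(V;g_1,\ldots,g_n)$, and it is additive on short exact sequences of such data.
\item[{\em (c)}] If $G$ is an abelian group of automorphisms of $V$, then the symbol is multilinear and antisymmetric on $G^n$. In particular, it vanishes if some $g_i$ is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the functor is extension of scalars along a ring map $L\to A$, so it respects products. In (b), isomorphic data give isomorphic functors. A short exact sequence gives a short exact sequence of functors, to which the additivity theorem applies. In (c), the functor is extension of scalars along $L\to\bZ[G]$ followed by $-\otimes_{\bZ[G]}V$. The symbol is therefore the image of the product $[g_1]\cdots[g_n]\in\K_n(\bZ[G])$ under a homomorphism which does not depend on the $g_i$. This product is multilinear and antisymmetric.
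\end{proof}

\section{Loday symbols}\label{sec:loday}

Throughout this section, $A$ is a local ring, $I\subseteq A$ is an ideal with $I^2=0$, and $n\geq 2$. The map $X\mapsto 1+X$ embeds the additive group $\Mat_n(I)$ in $\GL_n(A)$. For $X_1,\ldots,X_n\in\Mat_n(I)$, we set
\[
\Phi(X_1,\ldots,X_n)=[A^n;1+X_1,\ldots,1+X_n].
\]
By Lemma~\ref{lem:symbol}, the function $\Phi$ is additive in each variable, antisymmetric, and invariant under simultaneous conjugation by $\GL_n(A)$.

\begin{definition}[Loday symbols]
For $x_1,\ldots,x_n\in I$, let
\[
\lod{x_1,\ldots,x_n}=\Phi(x_1E_{2,1},\,x_2E_{3,2},\,\ldots,\,x_{n-1}E_{n,n-1},\,x_nE_{1,n})\in\K_n(A).
\]
\end{definition}

We will not need to compare this normalization with the one in~\cite{loday-symbols}.

\begin{lemma}[Multilinearity]\label{lem:balanced}
The Loday symbol induces a homomorphism $I^{\otimes_An}\to\K_n(A)$.
\end{lemma}

\begin{proof}
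It is additive in each variable because $\Phi$ is. Let $u\in A^\times$ and $1\leq i<n$. Conjugation by the diagonal matrix with entry $u$ in position $i+1$ and entry $1$ elsewhere multiplies the $i$th matrix by $u$ and the $(i+1)$st by $u^{-1}$, and fixes the others. Hence
\[
\lod{\ldots,ux_i,x_{i+1},\ldots}=\lod{\ldots,x_i,ux_{i+1},\ldots}.
\]
Both sides are additive in $u$. The units generate the additive group of a local ring, so the equality holds for all $u\in A$.
\end{proof}

\begin{proposition}[Expansion of a Steinberg symbol]\label{prop:expansion}
For $x_1,\ldots,x_n\in I$, we have
\[
\iota\{1+x_1,\ldots,1+x_n\}=\sum_{\pi\in\Sigma_n,\ \pi(1)=1}\sgn(\pi)\,\lod{x_1,x_{\pi(2)},\ldots,x_{\pi(n)}}.
\]
\end{proposition}

\begin{proof}
Write $[n]=\{1,\ldots,n\}$. For a function $f\colon[n]\to[n]$, let
\[
\Phi_f=\Phi(x_1E_{f(1),1},\ldots,x_nE_{f(n),n}).
\]
Fix a nonempty subset $U\subseteq[n]$ and put $X_j=x_j\sum_{i\in U}E_{i,j}$. Additivity in each variable gives
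\[
\Phi(X_1,\ldots,X_n)=\sum_{f\colon[n]\to U}\Phi_f.
\]

We can also compute the left-hand side directly. Let $v\in A^n$ be the sum of the basis vectors indexed by $U$. The submodule $Av$ is a free direct summand containing the image of every $X_j$. It is therefore stable under each $1+X_j$, and these automorphisms act trivially on $A^n/Av$. Moreover, $X_jv=x_jv$ if $j\in U$ and $X_jv=0$ otherwise. Lemma~\ref{lem:symbol} now gives
\[
\sum_{f\colon[n]\to U}\Phi_f=
\begin{cases}
\iota\{1+x_1,\ldots,1+x_n\}&\text{if $U=[n]$,}\\
0&\text{otherwise.}
\end{cases}
\]
This also holds for $U=\emptyset$. Multiply by $(-1)^{n-|U|}$ and sum over all $U$. By inclusion--exclusion, only the surjective functions remain, so
\begin{equation}\label{eq:permutations}
\iota\{1+x_1,\ldots,1+x_n\}=\sum_{f\in\Sigma_n}\Phi_f.
\end{equation}

Suppose that the permutation $f$ is not an $n$-cycle. Then $[n]=U\sqcup U'$ with $U$ and $U'$ nonempty and stable under $f$. The matrices $x_jE_{f(j),j}$ preserve the decomposition $A^n=A^U\oplus A^{U'}$. Those with $j\in U'$ vanish on $A^U$, and those with $j\in U$ vanish on $A^{U'}$. Hence $\Phi_f=0$ by Lemma~\ref{lem:symbol}(b) and (c).

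The $n$-cycles $f$ correspond bijectively to the permutations $\pi$ fixing $1$, by the rule $\pi(i)=f^{i-1}(1)$. Reordering the arguments of $\Phi_f$ by $\pi$ introduces the sign $\sgn(\pi)$ and puts $x_{\pi(i)}E_{\pi(i+1),\pi(i)}$ in the $i$th place, with indices read modulo $n$. Conjugating by a permutation matrix then gives $\Phi_f=\sgn(\pi)\lod{x_{\pi(1)},\ldots,x_{\pi(n)}}$. Substitute this into~\eqref{eq:permutations}.
\end{proof}

\section{Antisymmetrization}\label{sec:alt}

For a module $N$ over a ring $S$, the antisymmetrization map is
\[
\alt\colon\Lambda^r_SN\to N^{\otimes_Sr},\qquad x_1\wedge\cdots\wedge x_r\mapsto\sum_{\pi\in\Sigma_r}\sgn(\pi)\,x_{\pi(1)}\otimes\cdots\otimes x_{\pi(r)}.
\]
It is split injective when $N$ is free. We construct a module for which no nonzero multiple of the identity of $\Lambda^r_SN$ factors through it.

\begin{construction}[A generic linear relation]\label{const:module}
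Fix a prime power $p^s>1$ dividing $r!$. Let $W$ be the free $\bZ/p^s$-module on $e_0,\ldots,e_r$, and set
\[
S=(\bZ/p^s)[y_0,\ldots,y_r]/(y_0,\ldots,y_r)^2,\qquad \rho=\sum_iy_ie_i,\qquad N=(S\otimes W)/S\rho.
\]
Let $Q=\Lambda^r_SN$. Since $y_i\rho=0$ for all $i$, the grading by degree in the $y_i$ takes the form $Q=Q_0\oplus Q_1$, where
\begin{equation}\label{eq:Q}
Q_0=\Lambda^rW,\qquad Q_1=\Bigl(\bigoplus_iy_i\Lambda^rW\Bigr)\Big/\Bigl\{\sum_iy_i\,e_i\wedge\beta:\beta\in\Lambda^{r-1}W\Bigr\}.
\end{equation}
Finally, let $M=\Hom_{\bZ}(Q,\bQ/\bZ)$ with its natural $S$-module structure. The ring $S$ is finite and local, and $M$ and $N$ are finite.
\end{construction}

\begin{lemma}\label{lem:rigid}
For every $S$-linear map $\varphi\colon N^{\otimes_Sr}\to Q$, the endomorphism $\varphi\circ\alt$ of $Q$ is zero modulo $(y_0,\ldots,y_r)$.
\end{lemma}

\begin{proof}
Let $\varphi_0\colon W^{\otimes r}\to\Lambda^rW$ be the reduction of $\varphi$. Fix an index $j$, and fix elements of $W$ in all places except the $j$th. Putting $\rho$ in the $j$th place gives
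\[
\sum_iy_i\,\varphi_0(\ldots,e_i,\ldots)=0\quad\text{in $Q_1$.}
\]
By~\eqref{eq:Q}, there is a single $\beta\in\Lambda^{r-1}W$ with $\varphi_0(\ldots,e_i,\ldots)=e_i\wedge\beta$ for all $i$. Thus, $\varphi_0(\ldots,w,\ldots)=w\wedge\beta$ for all $w\in W$.

It follows that the multilinear function
\[
\psi(w_1,\ldots,w_{r+1})=\varphi_0(w_1,\ldots,w_r)\wedge w_{r+1}\in\Lambda^{r+1}W
\]
vanishes whenever $w_{r+1}=w_j$ for some $j\leq r$. It therefore changes sign under each transposition $(j,r+1)$. These transpositions generate $\Sigma_{r+1}$, so $\psi$ is antisymmetric. The pairing $\Lambda^rW\times W\to\Lambda^{r+1}W$ is perfect, so $\varphi_0$ is antisymmetric as well. Hence
\[
\varphi_0(\alt(w_1\wedge\cdots\wedge w_r))=r!\,\varphi_0(w_1,\ldots,w_r)=0.\qedhere
\]
\end{proof}

\begin{proposition}[The kernel of antisymmetrization]\label{prop:kernel}
In Construction~\ref{const:module}, the kernel of
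\[
\id\otimes\alt\colon M\otimes_S\Lambda^r_SN\to M\otimes_SN^{\otimes_Sr}
\]
contains an element of order $p^s$.
\end{proposition}

\begin{proof}
For a finite $S$-module $X$, the Pontryagin dual of $M\otimes_SX$ is naturally $\Hom_S(X,Q)$. The dual of the kernel is therefore the cokernel of
\[
\Hom_S(N^{\otimes_Sr},Q)\to\Hom_S(Q,Q),\qquad\varphi\mapsto\varphi\circ\alt.
\]
If $c\cdot\id_Q$ lies in the image for an integer $c$, then $c$ kills the nonzero free $\bZ/p^s$-module $Q_0$ by Lemma~\ref{lem:rigid}, so $p^s$ divides $c$. Thus, the class of $\id_Q$ has order $p^s$ in the cokernel. A finite abelian group is isomorphic to its dual, which proves the claim.
\end{proof}

\begin{remark}[Base change]\label{rem:basechange}
Tensor and exterior powers commute with base change. The conclusion of Proposition~\ref{prop:kernel} therefore persists after extending $M$ and $N$ along any faithfully flat map $S\to S'$.
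\end{remark}

\section{Artinian rings}\label{sec:artin}

We detect classes in Milnor $\K$-theory with the following form of the logarithmic derivative.

\begin{definition}[Leading terms]\label{def:leading}
Let $T$ be a module over a local ring $S$. The formula $c+x\mapsto c^{-1}x$, for $c\in S^\times$ and $x\in T$, defines a homomorphism $(S\oplus T)^\times\to T$. If $u=c+x$ and $1-u$ are units, then both are sent to multiples of $x$, so the wedge product of their images is zero. We obtain homomorphisms
\[
\lambda\colon\KM_n(S\oplus T)\to\Lambda^n_ST,
\]
natural in the pair $(S,T)$, with $\lambda\{1+x_1,\ldots,1+x_n\}=x_1\wedge\cdots\wedge x_n$.
\end{definition}

\begin{proposition}[Classes in the kernel]\label{prop:criterion}
Let $M$ and $N$ be modules over a local ring $S$, let $A=S\oplus(M\oplus N)$, and let $r\geq 1$. Suppose that
\[
z=\sum_\alpha m_\alpha\otimes x_{\alpha,1}\wedge\cdots\wedge x_{\alpha,r}\in M\otimes_S\Lambda^r_SN
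\]
is killed by $\id\otimes\alt$. Then the class
\[
\xi=\sum_\alpha\{1+m_\alpha,1+x_{\alpha,1},\ldots,1+x_{\alpha,r}\}\in\KM_{r+1}(A)
\]
satisfies $\iota(\xi)=0$ and $\lambda(\xi)=z$, where $M\otimes_S\Lambda^r_SN$ is viewed as a direct summand of $\Lambda^{r+1}_S(M\oplus N)$.
\end{proposition}

\begin{proof}
The second equality holds by definition. For the first, let $I=M\oplus N$. By Proposition~\ref{prop:expansion}, the class $\iota(\xi)$ is the image of $(\id\otimes\alt)(z)$ under
\[
M\otimes_SN^{\otimes_Sr}\to I^{\otimes_A(r+1)}\to\K_{r+1}(A),
\]
where the second map is that of Lemma~\ref{lem:balanced}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=n-1$, and let $C$ be the quotient by $p^s$ of a Cohen ring of $k$. Then $C$ is an Artinian local ring with residue field $k$, faithfully flat over $\bZ/p^s$. Tensor the objects of Construction~\ref{const:module} with $C$, and keep the names $S$, $M$, and $N$. By Proposition~\ref{prop:kernel} and Remark~\ref{rem:basechange}, there is an element $z$ of order $p^s$ in the kernel of $\id\otimes\alt$. Let $A$ and $\xi$ be as in Proposition~\ref{prop:criterion}. Then (1) holds. The ring $A$ is local with residue field $k$, contains $C$, and is finite over $C$. This gives (3).

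We have $p^s\xi=0$ because $(1+m_\alpha)^{p^s}=1+p^sm_\alpha=1$. The map $\lambda$ factors through $\KM_n(A)/p^s$ and sends $\xi$ to $z$. Hence $\xi$ has order $p^s$ both in $\KM_n(A)$ and in this quotient.

By its definition in~\cite{kerz-finite}, the group $\KMhat_n(A)$ is a subgroup of $\KM_n(A(t))$, where $A(t)$ is the localization of $A[t]$ at the extension of the maximal ideal. We have $A(t)=S(t)\oplus\bigl((M\oplus N)\otimes_SS(t)\bigr)$, and the image of $\xi$ has leading term $z\otimes1$. This element has order $p^s$ since $S\to S(t)$ is faithfully flat. This completes the proof of (2).
\end{proof}

\begin{example}[Verification of Example~\ref{ex:three}]\label{ex:check}
Let $k$ have characteristic $2$. Take $S=k[y_0,y_1,y_2]/(y_0^2,y_1^2,y_2^2)$, let $M$ be free on $m$, and let $N=S^3/S\rho$ with $\rho=\sum_iy_ie_i$. The element $\omega=\sum_{i<j}y_iy_j\,e_i\wedge e_j$ satisfies $\alt(\omega)=\rho\otimes\rho=0$.

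To see that $\omega\neq0$ in $\Lambda^2N=\Lambda^2S^3/(\rho\wedge S^3)$, use the $\bZ^3$-grading in which the $y_i$ have the standard degrees and $\deg e_i=-\deg y_i$. Both $\rho$ and $\omega$ have degree zero, and the degree zero part of $S^3$ is spanned by the $y_ie_i$. For $c_i\in k$, we have
\[
\rho\wedge\sum_ic_iy_ie_i=\sum_{i<j}(c_i+c_j)\,y_iy_j\,e_i\wedge e_j.
\]
The three coefficients here add up to $0$, whereas those of $\omega$ add up to $1$. Now apply Proposition~\ref{prop:criterion} to $z=m\otimes\omega$.
\end{example}

\begin{remark}[A fixed residue field]
Let $k$ be algebraically closed of characteristic $p$, and let $n\geq2$. Then $\KM_n(k)$ is uniquely divisible~\cite{bass-tate}, so it injects into $\K_n(k)$. For an Artinian local ring $(A,\mathfrak m)$ with residue field $k$, the kernel of $\KM_n(A)\to\KM_n(k)$ is generated by symbols with an entry in the $p$-group $1+\mathfrak m$. The kernel of $\iota$ is therefore a $p$-group. By Theorem~\ref{thm:main}, its largest possible exponent is exactly the $p$-part of $(n-1)!$.
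\end{remark}

\section{Integral domains}\label{sec:domains}

To prove Theorem~\ref{thm:domain}, we first find a domain $B$ and a Milnor class on $B$ whose image in Quillen $\K$-theory vanishes modulo a single element $a$. We then attach a second branch and multiply by a symbol which sees only the reduction modulo $a$. Finally, we exchange the two branches by a Galois involution and take a norm.

\subsection{Crossing branches}

The symbol in the next lemma is the one which generates the relative $\K_2$ of the coordinate axes over $\bZ$, as computed by Dennis and Krusemeyer~\cite{dk}. For a general description of the $\K$-theory of such gluings, see Land and Tamme~\cite{land-tamme}. We give a direct proof of the statement we need.

\begin{lemma}\label{lem:branches}
Let $a$ be a nonzerodivisor in a ring $B$, and let $R$ be a local $B$-algebra. Suppose that $a$ maps into the maximal ideal of $R$, and that $b$ is an element of this ideal with $ab=0$. If $\eta\in\K_m(B)$ vanishes in $\K_m(B/a)$, then
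\[
\iota\{1+a,1+b\}\cdot\eta=0\quad\text{in $\K_{m+2}(R)$.}
\]
\end{lemma}

\begin{proof}
Let $\overline R=R\otimes^{\mathbf L}_BB/a$. It is represented by the Koszul algebra $D=R\oplus R\epsilon$, with $\epsilon$ in degree $1$ and $d\epsilon=a$. Since $D$ is a perfect $R$-module, restriction of scalars gives a $\K_*(R)$-linear transfer $i_*\colon\K_*(\overline R)\to\K_*(R)$. The map $B\to\overline R$ factors through $B/a$, so $\eta$ vanishes in $\K_m(\overline R)$. By the projection formula, it suffices to show that $\iota\{1+a,1+b\}$ lies in the image of $i_*$.

The cycle $b\epsilon$ defines an element of $\pi_1\overline R\cong\pi_2\B\GL_1(\overline R)$ and hence a class $\beta\in\K_2(\overline R)$. Let $h$ denote multiplication by $\epsilon$ on $D$, and let $\Aut_R(D)$ be the space of self-equivalences of $D$. Then $i_*\beta$ is the image in $\K_2(R)$ of
\[
bh\in\mathrm{H}_1(\End_R(D))\cong\pi_2\B\Aut_R(D).
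\]

We identify this class using a torus. A map from $S^1\times S^1$ to the space $\K(R)$ has a \emph{top class} in $\K_2(R)$, namely the image of the top cell in the splitting $\Sigma^\infty_+(S^1\times S^1)\simeq(\bS\oplus\bS[1])^{\otimes2}$. The top class of the tautological map $\B\bZ^2\to\K(\bZ[t_1^{\pm1},t_2^{\pm1}])$ is the product $[t_1][t_2]$.

Let $u$ be multiplication by $1+a$ on $D$. Let $g$ be the identity in degree $0$ and multiplication by $1+b$ in degree $1$; this is a chain map because $ab=0$. The automorphisms $u$ and $g$ commute strictly, so they define a map
\[
\tau\colon S^1\times S^1\to\B\Aut_R(D)\to\K(R).
\]
Its top class is the image of $[t_1][t_2]$ under the functor on perfect complexes given by tensoring with $D$. Additivity for the filtration of $D$ by degree shows that this class is
\begin{equation}\label{eq:top}
[R;1+a,1]-[R;1+a,1+b]=-\iota\{1+a,1+b\}.
\end{equation}

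On the other hand, a pointed map from the torus to $\B\Aut_R(D)$ amounts to two points $u,g$ of $\Aut_R(D)$ and a path from $u$ to $gug^{-1}$. For $\tau$, the path is constant. Since $dh+hd=a$, the homotopy $h$ is a path from $1$ to $u$. Moving $u$ back along this path deforms $\tau$ into the map given by $1$, $g$, and the loop which runs along $h$ and returns along $ghg^{-1}=(1+b)h$. This loop has class $-bh$.

The map given by $1$, $g$, and the constant loop factors through the projection to a circle, so its top class is zero. Changing the path by a loop amounts to pinching a $2$-sphere off the torus, and it changes the top class by the image of that loop, up to sign. Hence the top class of $\tau$ is $\pm i_*\beta$. Comparison with~\eqref{eq:top} finishes the proof.
\end{proof}

\subsection{Quadratic norms}

The next lemma uses the argument of Bass and Tate~\cite{bass-tate} for quadratic extensions of fields. Recall that $\KM_*$ of a local ring with infinite residue field is graded-commutative~\cite{ns}.

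\begin{lemma}\label{lem:norm}
Let $R_0\to R$ be a finite \'etale extension of degree $2$ between local rings with infinite residue fields, with Galois involution $\sigma$. If $\xi\in\KM_n(R)$ and $\iota(\xi)=0$, then there is a class $\xi_0\in\KM_n(R_0)$ with $\iota(\xi_0)=0$ whose image in $\KM_n(R)$ is $\xi+\sigma\xi$.
\end{lemma}

\begin{proof}
Let $k_0\subseteq k$ be the residue fields; this is a quadratic extension. We claim that $\KM_2(R)$ is equal to the subgroup $H$ generated by the symbols with an entry in $R_0^\times$.

Suppose first that $v,v'\in R^\times$ have distinct nontrivial classes in $k^\times/k_0^\times$. Then they form an $R_0$-basis of $R$, so $1=cv+c'v'$ with $c,c'\in R_0$. Both $c$ and $c'$ are units, since neither $v$ nor $v'$ has residue in $k_0$. The Steinberg relation $\{cv,c'v'\}=0$ gives $\{v,v'\}\in H$. In general, the group $k^\times/k_0^\times$ is infinite, so we can write $v=v_1v_2$ and $v'=v'_1v'_2$ with every pair $(v_i,v'_j)$ as above. This proves the claim.

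By induction, we can write $\xi=\sum_i\{v_i\}\zeta_i$ with $v_i\in R^\times$ and $\zeta_i\in\KM_{n-1}(R_0)$. Put $\xi_0=\sum_i\{v_i\,\sigma(v_i)\}\zeta_i$. Its image in $\KM_n(R)$ is $\xi+\sigma\xi$. The transfer $\K_1(R)\to\K_1(R_0)$ is the norm, so the projection formula shows that $\iota(\xi_0)$ is the transfer of $\iota(\xi)=0$.
\end{proof}

\subsection{The examples}

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
Let $r=n-3$. Let $P_0$ be the localization of $\bZ[w,y_0,\ldots,y_r]$ at the prime ideal $(p,y_0,\ldots,y_r)$. If $s=1$, we may instead use the quotient of this ring by $p$, in which case all rings below have characteristic $p$. The residue field of $P_0$ is $\bF_p(w)$. Obtain $P$ from $P_0$ by adjoining a root of a monic quadratic polynomial over $\bZ$ which is irreducible modulo $p$. Then $P$ is a regular local ring, \'etale of degree $2$ over $P_0$. Denote its Galois involution by $\sigma$.

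The ring $P/\bigl((p^s)+(y_0,\ldots,y_r)^2\bigr)$ is faithfully flat over the ring $S$ of Construction~\ref{const:module}. Extend $M\oplus N$ to this ring and regard the result as a $P$-module $T$. Let $A=P\oplus T$. Propositions~\ref{prop:kernel} and~\ref{prop:criterion}, together with Remark~\ref{rem:basechange}, give a class $\overline\eta\in\KM_{n-2}(A)$ such that $\iota(\overline\eta)=0$ and $\lambda(\overline\eta)$ has order $p^s$. It is a sum of symbols with entries in $1+T$.

\smallskip
\emph{One branch.} Choose generators of the $P$-module $T$. They define a surjection $F=P[x_1,\ldots,x_q]\to A$; let $J$ be its kernel. Consider the extended Rees algebra
\[
B^\circ=F[a,\,a^{-1}J]\subseteq F[a^{\pm1}].
\]
It is a domain. Since $J\subseteq aB^\circ$, the map $F\to B^\circ/a$ factors through $A$. The quotient of $B^\circ$ by the ideal generated by $a^{-1}J$ is $A[a]$, which surjects onto the trivial square-zero extension $P\oplus(T\oplus Pa)$. Let $B$ be the localization of $B^\circ$ at the preimage of the maximal ideal of this last ring. We obtain $P$-algebra maps
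\[
\kappa\colon B\to P\oplus(T\oplus Pa)\qquad\text{and}\qquad e\colon B\to P,
\]
where $e$ is $\kappa$ followed by the projection. Let $I=\ker(e)$.

Lift each entry $1+x$ of $\overline\eta$ to $1+\widetilde x$, with $\widetilde x$ a $P$-linear form in $x_1,\ldots,x_q$. This gives a class $\eta\in\KM_{n-2}(B)$. Its image in $\K_{n-2}(B/a)$ is the image of $\iota(\overline\eta)$, and hence is zero.

\smallskip
\emph{Two branches.} Consider the local ring
\[
R=\{(b,b')\in B\times B: e(b)=\sigma e(b')\}.
\]
It is a $B$-algebra by $b\mapsto(b,\sigma e(b))$. As a $P$-module, it is $P\oplus I_1\oplus I_2$, where $I_1=I\times0$ and $I_2=0\times I$. The element $a$ maps to $a_1=(a,0)$, and $a_2=(0,a)$ satisfies $a_1a_2=0$. By Lemma~\ref{lem:branches}, the class
\[
\xi=\{1+a_1,1+a_2\}\cdot\eta\in\KM_n(R)
\]
satisfies $\iota(\xi)=0$.

Exchanging the two factors defines an involution of $R$ which extends $\sigma$, and which we denote by the same letter. Let $c\colon I\to P$ be the coefficient of $a$ in $\kappa$. Define a $P$-linear map
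\[
\kappa'\colon R\to P\oplus(T\oplus Pa_1\oplus Pa_2)
\]
to be the identity on $P$, to be $\kappa$ on $I_1$ (with $a$ renamed $a_1$), and to send $(0,b')\in I_2$ to $\sigma(c(b'))\,a_2$. This map kills $(I_1+I_2)^2$, so it is a ring map to the trivial square-zero extension. It sends each entry $1+(0,\widetilde x)$ of $\sigma\eta$ to $1$, and so it kills $\sigma\xi$. Therefore,
\begin{equation}\label{eq:detect}
\lambda\bigl(\kappa'(\xi+\sigma\xi)\bigr)=a_1\wedge a_2\wedge\lambda(\overline\eta),
\end{equation}
and this element has order $p^s$.

\smallskip
\emph{Descent.} Let $R_0=R^\sigma$. Projection to the first factor identifies $R_0$ with the subring $P_0+I$ of $B$, so $R_0$ is a local domain with residue field $\bF_p(w)$. It is a localization of $P_0+(I\cap B^\circ)$. The latter ring is of finite type over $P_0$ by the Artin--Tate lemma, since $B^\circ$ is finite over it.

Galois descent along $P_0\to P$ gives $R=R_0\otimes_{P_0}P$, so Lemma~\ref{lem:norm} applies. We obtain a class $\xi_0$ in the kernel of $\KM_n(R_0)\to\K_n(R_0)$ which maps to $\xi+\sigma\xi$. Its order is finite by the Nesterenko--Suslin bound, and it is divisible by $p^s$ by~\eqref{eq:detect}. A suitable multiple of $\xi_0$ has order $p^s$.
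\end{proof}

\section{Hochschild homology and motivic cohomology}\label{sec:applications}

Let $\HH_*(A/C)$ be the homology of the usual complex with terms $A^{\otimes_C(n+1)}$. The antisymmetrization map $\varepsilon\colon\Omega^n_{A/C}\to\HH_n(A/C)$ is given by
\[
\varepsilon(a_0\,da_1\cdots da_n)=\sum_{\pi\in\Sigma_n}\sgn(\pi)\,a_0\otimes a_{\pi(1)}\otimes\cdots\otimes a_{\pi(n)}.
\]

\begin{proposition}\label{prop:hh}
Let $p^s>1$ be a prime power dividing $n!$, and let $C$ be a faithfully flat $\bZ/p^s$-algebra. There is a $C$-algebra $A$, finite as a $C$-module, such that the kernel of $\varepsilon\colon\Omega^n_{A/C}\to\HH_n(A/C)$ contains an element of order $p^s$.
\end{proposition}

\begin{proof}
Apply Construction~\ref{const:module} with $r=n$ and tensor with $C$. Let $T=M\oplus N$ and $A=S\oplus T$. Choose $z=\sum_\alpha m_\alpha\otimes x_{\alpha,1}\wedge\cdots\wedge x_{\alpha,n}$ of order $p^s$ in the kernel of $\id\otimes\alt$, and put
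\[
\omega=\sum_\alpha m_\alpha\,dx_{\alpha,1}\cdots dx_{\alpha,n}.
\]
The projection $A\to T$ is a derivation. The induced map $\Omega^{n+1}_{A/C}\to\Lambda^{n+1}_ST$ sends $d\omega$ to $z$, so $\omega$ has order $p^s$.

Every chain $t_0\otimes\cdots\otimes t_n$ with all $t_i\in T$ is a Hochschild cycle. For $c\in S$ and $0\leq i<n$, the boundary of $t_0\otimes\cdots\otimes t_i\otimes c\otimes t_{i+1}\otimes\cdots\otimes t_n$ is, up to sign,
\[
(\cdots\otimes t_ic\otimes t_{i+1}\otimes\cdots)-(\cdots\otimes t_i\otimes ct_{i+1}\otimes\cdots).
\]
These cycles therefore define a homomorphism $T^{\otimes_S(n+1)}\to\HH_n(A/C)$. It sends $(\id\otimes\alt)(z)=0$ to $\varepsilon(\omega)$.
\end{proof}

Taking $C=\bZ/p^s$ or $C=k$ gives the statements on Hochschild homology in the introduction.

For the last application, we use the following results of Elmanto and Morrow~\cite{em} about a local ring $A$ containing a field. There is a multiplicative decreasing filtration $\Fil^\star\K(A)$ on the nonconnective $\K$-theory of $A$, with $\Fil^0\K(A)=\K(A)$ and $\pi_i\gr^j\K(A)=\mathrm{H}^{2j-i}_{\mathrm{mot}}(A,\bZ(j))$. Its spectral sequence is the motivic spectral sequence. Units of $A$ lift to $\pi_1\Fil^1\K(A)$, and products of the resulting classes in $\mathrm{H}^1_{\mathrm{mot}}(A,\bZ(1))$ induce an isomorphism $\KMhat_n(A)\cong\mathrm{H}^n_{\mathrm{mot}}(A,\bZ(n))$.

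\begin{proposition}\label{prop:motivic}
Let $n>p$, and let $A$ and $\xi$ be as in Theorem~\ref{thm:main} with $s=1$. The class of $\xi$ in $\mathrm{H}^n_{\mathrm{mot}}(A,\bZ(n))$ is nonzero, and it is killed by a differential in the motivic spectral sequence.
\end{proposition}

\begin{proof}
The class is nonzero by Theorem~\ref{thm:main}(2). By multiplicativity, it lifts to an element $\widetilde\xi\in\pi_n\Fil^n\K(A)$ whose image in $\K_n(A)$ is $\iota(\xi)=0$. Let $j<n$ be the largest integer such that $\widetilde\xi$ vanishes in $\pi_n\Fil^j\K(A)$. The image of $\widetilde\xi$ in $\pi_n\Fil^{j+1}\K(A)$ is then the boundary of an element of $\pi_{n+1}\gr^j\K(A)$. Thus, the class of $\xi$ is hit by a differential starting in weight $j$, unless a shorter differential has already killed it.
\end{proof}

\end{document}
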